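\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newenvironment{demo}[1][]{\noindent\textbf{Proof#1:} }{\hfill$\square$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\wtx}{\tilde X}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\To}{\longrightarrow}

\title{Entire curves and Kazhdan's property for compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish a Schwarz lemma for holomorphic $1$-forms with values in unitary local systems of infinite rank. We deduce that if a compact K\"ahler manifold has a Zariski dense entire curve, or a vanishing Kobayashi--Royden pseudometric, then its fundamental group has no reduced first cohomology in weakly mixing unitary representations. In the first case the group has Kazhdan's property (T) as soon as all finite \'etale covers have irregularity zero, and it is then finite if it is amenable. Campana's conjectures predict that such groups are almost abelian, which was known for the linear quotients in the case of entire curves. The same lemma gives the Green--Griffiths--Lang conjecture for a class of manifolds with non-linear fundamental group.
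\end{abstract}

\section{Introduction}

Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n$, with universal cover $\wtx$ and fundamental group $\Gamma$. We write $d_X$ for the Kobayashi pseudodistance and $k_X$ for the Kobayashi--Royden pseudometric, of which $d_X$ is the integrated form \cite{Ko98}.

\begin{defi}
A unitary representation $\pi$ of $\Gamma$ on a separable complex Hilbert space $H$ is \textbf{weakly mixing} if it has no non-zero invariant subspace of finite dimension. Its \textbf{reduced cohomology} $\overline{H}{}^1(\Gamma,\pi)$ is the space of $1$-cocycles modulo pointwise limits of coboundaries.
\end{defi}

Reduced cohomology can be non-zero for groups which have no infinite linear quotient. Indeed, any finitely generated group without Kazhdan's property (T) has a unitary representation with $\overline{H}{}^1\neq0$, by \cite{Mok95,KS97} and \cite[Th. 0.2]{Sh00}. This applies to all infinite amenable groups, and to all infinite groups with the Haagerup property.

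Campana conjectured in \cite{Ca04} that special manifolds have almost abelian fundamental groups. He also conjectured that they are characterised by the vanishing of $d_X$, and by the presence of a Zariski dense entire curve. Together, these statements predict the following.

\begin{conj}[\cite{Ca04}]\label{conj}
If $X$ contains a Zariski dense entire curve, or if $d_X\equiv0$, then $\Gamma$ is almost abelian.
\end{conj}

The abelianity of special manifolds was proved for threefolds by Campana and Claudon \cite{CC14}, and in all dimensions in the recent preprint \cite{OAI26}. This does not settle Conjecture \ref{conj}. One would still have to show that $X$ is special, which is a form of the Green--Griffiths--Lang conjecture. The latter has been announced for surfaces \cite{Surf26} and is open from dimension $3$ on. The results we know on Conjecture \ref{conj} in arbitrary dimension concern entire curves and \emph{linear} quotients of $\Gamma$: see Yamanoi \cite{Ya10}, and also \cite{Zu96,CCE15,CDY}.

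Our main result has no linearity assumption.

\begin{thm}\label{main}
Assume that $X$ contains a Zariski dense entire curve, or that $d_{\wtx}\equiv0$ (for instance, that $k_X\equiv0$). Then $\overline{H}{}^1(\Gamma,\pi)=0$ for every weakly mixing unitary representation $\pi$.
\end{thm}

In the terminology of \cite{Sh04}, $\Gamma$ has property $H_{FD}$. For the quotients of $\Gamma$ we obtain:

\begin{cor}\label{kazhdan}
A quotient $Q$ of $\Gamma$ has property (T) in each of the following cases.
\begin{enumerate}[1.]
\item $X$ contains a Zariski dense entire curve, and no finite index subgroup of $Q$ maps onto $\ZZ$.
\item $d_X\equiv0$, and all complex linear representations of $Q$ have finite image.
\end{enumerate}
In both cases $Q$ is finite if it is amenable or has the Haagerup property.
\end{cor}

Thus, for manifolds with a Zariski dense entire curve and no irregular finite \'etale cover, only Kazhdan groups could contradict Conjecture \ref{conj}. We do not exclude these groups, and so we do not prove the full conjecture. When $X$ is irregular, we do not prove that the kernel of $\Gamma\to\pi_1(\mathrm{Alb}(X))$ has property (T) either.

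The proof gives an actual hyperbolicity statement. Recall that an infinite group is \emph{just infinite} if all its proper quotients are finite. A quotient $Q$ of $\Gamma$ is \emph{generically large} if the fundamental group of any positive-dimensional compact submanifold through a very general point has infinite image in $Q$, and likewise for resolutions of subvarieties.

\begin{cor}\label{ggl}
Assume that $\Gamma$ has a generically large just infinite quotient which is not linear over $\CC$ and does not have property (T). Then $X$ is Kobayashi hyperbolic modulo a proper analytic subset $E$. In particular $E$ contains all entire curves.
\end{cor}

The group-theoretic hypotheses hold for any amenable just infinite quotient which is not almost abelian.

Holomorphic forms with Hilbert coefficients go back to Mok \cite{Mok95} and Korevaar--Schoen \cite{KS97}. The closest earlier work in method is \cite{OAI26}. There one minimises the rank of maps to a Hilbert projective space, shows that the monodromy acts discretely on their image germs, and compactifies their fibres by a volume bound, in order to obtain a big line bundle. We borrow this scheme in Section \ref{leaf}. The use of the closure of the monodromy as a Lie group is also modelled on Molino's theory \cite{Mo88}. Bigness alone does not control entire curves, and the new point is Proposition \ref{flux}. It gives positivity on \emph{every} dominating subvariety of a projectivised tangent bundle, so that Nakamaye's theorem can be applied. No result of \cite{OAI26} is used.

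\section{Reduction to a Schwarz lemma}

A unitary representation $(\pi,H)$ of $\Gamma$ defines a flat Hilbert bundle $\HH$ on $X$. A $1$-form $\eta$ with values in $\HH$ is an $H$-valued form on $\wtx$ such that $\gamma^*\eta=\pi(\gamma)\eta$. We say that $\eta$ \emph{spans} $H$ if its values span a dense subspace. We consider the following condition on $\pi$:
\begin{itemize}
\item[(V)] if $X'\to X$ is finite \'etale, and $V$ is a flat bundle of finite rank on $X'$ whose monodromy factors through $\pi(\pi_1(X'))$, then every holomorphic bundle map $V\to\HH$ is zero.
\end{itemize}

\begin{lem}\label{condV}
A weakly mixing representation $\pi$ satisfies (V) if all linear representations of the group $\pi(\Gamma)$ have almost solvable image. It also satisfies (V) if $d_{\wtx}\equiv0$.
\end{lem}

This is proved in \S\ref{finite rank} and in the Appendix. The rest of the paper establishes:

\begin{thm}\label{schwarz}
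Let $\pi$ be weakly mixing and satisfy (V). Let $\eta\neq0$ be a closed holomorphic $1$-form with values in $\HH$ which spans $H$. Then there exist a finite \'etale cover $X'$ of $X$, a dense Zariski open subset $U\subset X'$, a proper holomorphic map $\varphi:U\to B^\circ$ to a complex manifold, and a continuous positive definite Finsler metric $F$ on $B^\circ$, such that
$$k_{X'}(v)\geq F(d\varphi(v))\quad\text{for all }v\in T_U,$$
and such that $\ker d\varphi=\ker\eta$ at the general point.
\end{thm}

The conclusion has two consequences, since $\varphi$ is not constant.

\textbf{There is no Zariski dense entire curve in $X$.} Such a curve would lift to $X'$ and meet $U$. As $k_{X'}$ vanishes on its tangent vectors, it would lie in a fibre of $\varphi$.

\textbf{The pseudodistance $d_X$ is not identically zero.} Take a smooth function $\lambda$ with compact support on $B^\circ$, non-constant on $\varphi(U)$, with $|d\lambda|\leq F$. By properness $\lambda\circ\varphi$ extends by zero to $X'$, and it is $1$-Lipschitz for $d_{X'}$. So $d_{X'}\not\equiv0$. Now suppose that $d_X\equiv0$. Each class of points of $X'$ at mutual distance zero is closed and maps onto $X$, because $d_X(x,y)$ is the minimum of the distances from a given lift of $x$ to the lifts of $y$. There are thus finitely many classes, hence only one, a contradiction.

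\medskip
\begin{demo}[ of Theorem \ref{main}]
Suppose that $\overline{H}{}^1(\Gamma,\pi)\neq0$. Lemma \ref{hodge} gives a closed holomorphic form $\eta\neq0$ with values in $\pi$ or in its conjugate. We replace $H$ by the closed span of its values.

If $X$ has a Zariski dense entire curve, the linear representations of $\Gamma$ are almost solvable by Lemma \ref{yamanoi}. So (V) holds under either hypothesis, by Lemma \ref{condV}. Since $d_{\wtx}\equiv0$ implies $d_X\equiv0$, the two consequences above give a contradiction.
\end{demo}

\begin{demo}[ of Corollary \ref{kazhdan}]
In case 1, the linear images of $Q$ are almost solvable by Lemma \ref{yamanoi}. They are then finite, since an infinite finitely generated almost solvable group has a finite index subgroup mapping onto $\ZZ$. In both cases, therefore, all affine actions of $Q$ in finite dimension have finite image, and $H^1(Q,\rho)=0$ for $\rho$ of finite dimension.

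Any unitary representation is the sum of a weakly mixing one and of finite-dimensional ones. If $Q$ fails to have (T), we thus get a weakly mixing $\pi$ with $\overline{H}{}^1(Q,\pi)\neq0$, hence with $\overline{H}{}^1(\Gamma,\pi)\neq0$. Lemmas \ref{hodge} and \ref{condV} allow us to apply Theorem \ref{schwarz}, and we reach a contradiction as before. Finally, a discrete Kazhdan group with the Haagerup property is finite.
\end{demo}

\begin{demo}[ of Corollary \ref{ggl}]
The linear representations of the given quotient $Q$ are not faithful, so they have finite image. As in the preceding proof, Theorem \ref{schwarz} applies to a weakly mixing representation $\pi$ of $Q$. It has infinite image, so it is faithful.

Let $C$ be a component of a general fibre of $\varphi$. On the lift of a tube around $C$, the form $\eta$ is pulled back from a small transversal ball, on which $\pi_1(C)$ acts trivially. So $\pi_1(C)$ fixes the values of $\eta$ on an open set. These values span $H$ by analytic continuation, and $\pi_1(C)$ has trivial image in $Q$. Generic largeness forces $C$ to be a point.

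Hence $k_{X'}$ dominates a continuous positive definite metric on a dense Zariski open set. The same is true of $k_X$, outside some proper analytic subset $E$. Integrating, we get $d_X(x,y)>0$ for $x\notin E$ and $y\neq x$.
\end{demo}

\section{Some basic facts on Hilbert local systems}

Weak mixing passes to subgroups of finite index. It implies that no non-zero compact operator commutes with $\pi$.

\subsection{Holomorphic forms and Gauss bundles}

\begin{lem}[\cite{Mok95,KS97}]\label{hodge}
If $\overline{H}{}^1(\Gamma,\pi)\neq0$, there is a non-zero closed holomorphic $1$-form with values in $\HH$ or in $\overline{\HH}$.
\end{lem}
\begin{demo}
Take a cocycle with non-zero reduced class, and a smooth map $u:\wtx\to H$ equivariant for the associated affine action. Let $\sigma$ be the component of $du$ orthogonal, in $L^2(X)$, to all exact $\HH$-valued forms. If $\sigma$ were zero, there would be equivariant maps of arbitrarily small energy. By the Poincar\'e inequality the cocycle would be a limit of coboundaries. So $\sigma\neq0$.

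The form $\sigma$ is weakly closed and coclosed. It is smooth, by the elliptic estimates for its scalar components summed over an orthonormal basis. By the K\"ahler identities and integration by parts, its components of types $(1,0)$ and $(0,1)$ are closed. One of them is non-zero.
\end{demo}

\begin{lem}\label{extension}
Let $s$ be a holomorphic map to $H$, defined on a complex manifold outside a nowhere dense analytic subset. If $\langle s,v\rangle$ extends holomorphically for all $v$ in a dense subspace, so does $s$.
\end{lem}
\begin{demo}
By the maximum principle, near any point, holomorphic functions are bounded by their supremum on a fixed compact set which avoids the analytic subset. So $s$ is locally bounded, and Riemann's theorem applies.
\end{demo}

In particular, by Hartogs' theorem, a map $V\to\HH$ as in (V) descends from any smooth modification.

Let $\eta$ be a closed holomorphic form spanning $H$, and let $r$ be its generic rank. The local forms $\langle\eta,v\rangle$ generate a coherent subsheaf of $\Omega^1_X$ of rank $r$. On a suitable K\"ahler modification $X_1$ of $X$, its pull-back modulo torsion is locally free. By Lemma \ref{extension}, the dual of this bundle is a holomorphic subbundle $N\subset\HH$ of rank $r$. It contains the image of $\eta$ and coincides with it at the general point.

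We call $N$ the \emph{Gauss bundle}, and the associated map $\wtx_1\to\mathrm{Gr}_r(H)$ the \emph{Gauss map}. Since $\eta$ is closed, $\ker\eta$ is a foliation of codimension $r$, and $\eta$ is generically pulled back from its local leaf spaces. So the Gauss map is constant along the leaves.

\begin{defi}
The form $\eta$ is \emph{pure} if its orthogonal projection to any non-zero closed subspace of $H$ invariant under a finite index subgroup still has generic rank $r$.
\end{defi}

\begin{lem}\label{pure}
On some finite \'etale cover, there are finitely many pure projections $\eta_1,\dots,\eta_m$ of $\eta$ such that $\bigcap_j\ker\eta_j=\ker\eta$ at the general point.
\end{lem}
\begin{demo}
Consider the non-zero closed subspaces invariant under a finite index subgroup. Each of them contains one on which the projection of $\eta$ is pure: take one where the rank is minimal. The closed span of these pure subspaces is $\Gamma$-invariant, and its orthogonal complement contains none of them. So it is $H$. At a point where $\eta$ has rank $r$, finitely many pure projections then suffice to cut out $\ker\eta$.
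\end{demo}

\subsection{Flat bundles of finite rank}\label{finite rank}

\begin{lem}\label{semistable}
If $\pi$ is weakly mixing and $V$ is a semistable bundle of degree $0$ on $X$, every holomorphic map $s:V\to\HH$ is zero.
\end{lem}
\begin{demo}
Suppose $s$ has generic rank $\rho\geq1$. The quotient $W=V/\ker s$ is torsion free, with $\deg W\geq0$. By Hartogs' theorem, $\Lambda^\rho s$ gives a non-zero holomorphic map $\sigma:\det W\to\Lambda^\rho\HH$. In local trivialisations, $\ddb\log\|\sigma\|^2$ is a positive current, and its mass is a positive multiple of $-\deg W$. So it vanishes, and the line spanned by $\sigma$ is constant. The image of $s$ is then an invariant subspace of finite dimension.
\end{demo}

A flat bundle with almost solvable monodromy is, on a finite cover, an extension of flat line bundles, and so is semistable there. This proves the first part of Lemma \ref{condV}; the hypothesis passes to finite index subgroups by induction of representations.

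We shall use the following factorisation theorem.

\begin{thm}[\cite{Zu96}; Th. 1, \cite{CCE15}]\label{zuo}
Let $\rho$ be a Zariski dense representation of $\Gamma$ in a connected semisimple complex algebraic group, with torsion free image. Then $\rho$ factors through a fibration from a smooth modification of $X$ onto a projective manifold.
\end{thm}

The cited results give a projective base for the Shafarevich map of $\rho$. The image of the general fibre group is finite, and the meridians of the discriminant have finite order. Both are trivial here, so $\rho$ descends to a smooth model of the base.

\begin{lem}\label{yamanoi}
If $X$ has a Zariski dense entire curve, every complex linear representation of $\Gamma$ has almost solvable image.
\end{lem}
\begin{demo}
For projective manifolds the image is even almost abelian \cite{Ya10}. In general, a counterexample would give, by Selberg's lemma, a representation as in Theorem \ref{zuo} with non-trivial target on some finite cover. The projective base inherits a Zariski dense entire curve, which contradicts \cite{Ya10}.
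\end{demo}

\section{Leaf spaces and fibrations}\label{leaf}

\subsection{The closure of the monodromy}\label{closure}

Let $M$ be a connected complex manifold on which a group acts holomorphically. Let $\psi$ be a holomorphic map from $M$ to $H$ or to $\mathrm{Gr}_r(H)$, equivariant for a unitary representation $\pi$. On the Zariski open set $M^\circ$ where $\psi$ has maximal rank, its fibres form a foliation, and $\psi$ embeds the small local leaf spaces.

Suppose also given an equivariant closed holomorphic $1$-form $\alpha$ spanning $H$, whose kernel is this foliation at the general point. We shrink $M^\circ$ so that this holds everywhere on it.

We identify two points of $M^\circ$ when there is a germ of isomorphism between their local leaf spaces compatible with $\psi$ and $\alpha$. Such a germ is unique. The quotient $Y$ is therefore a connected complex manifold, with the local leaf spaces as charts, and $p:M^\circ\to Y$ is a surjective submersion.

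It is Hausdorff. Indeed, take two small connected local leaf spaces centred at points that cannot be separated. Their images under $\psi$ have the same centre, and share open subsets arbitrarily near it. By analytic continuation they agree as germs, and so do the two forms.

The form $\alpha$ descends to $Y$ and is injective on each tangent space. It defines a K\"ahler metric on $Y$, for which $\|dp(v)\|=\|\alpha(v)\|$. The given group acts on $Y$ by holomorphic isometries, and $\ker\pi$ acts trivially.

Let $G$ be the closure of its image in the isometry group of $Y$. By the theorems of Myers--Steenrod and van Dantzig--van der Waerden, which do not require completeness, $G$ is a Lie group acting smoothly and properly. By continuity, $G$ acts holomorphically and preserves the inner products $\langle\alpha(v),\alpha(w)\rangle$, for tangent vectors $v,w$ at any two points. So $\pi$ extends to a strongly continuous unitary representation of $G$, with
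$$g^*\alpha=\pi(g)\alpha\qquad(g\in G).$$

\subsection{An averaging argument}

A holomorphic line subbundle $L\subset\HH$ carries an induced metric. We denote by $\theta_L$ the semipositive form given locally by $\ddb\log\|e\|^2$, with $e$ a holomorphic frame of $L$. It is the pull-back of the Fubini--Study form of $\PP(H)$.

\begin{prop}\label{flux}
Let $(Z,\kappa)$ be a connected compact K\"ahler manifold, and $\pi$ a weakly mixing representation of $\pi_1(Z)$. Let $L\subset\HH$ be a holomorphic line subbundle whose fibres, on $\tilde Z$, span a dense subspace of $H$. Then every closed holomorphic $1$-form $\eta$ with values in $\HH$ vanishes on $\ker\theta_L$ at the general point.
\end{prop}

When the leaves of $\ker\theta_L$ are the fibres of a fibration, the reason is simple. The fibre integral of $i\eta\otimes\bar\eta$ against a power of $\kappa$ is closed, so it is an invariant operator of trace class, and must vanish. We run this argument on $Y$, without knowing that the leaves are closed.

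\medskip
\begin{demo}
Let $l$ be the generic dimension of $\ker\theta_L$; we may assume $l\geq1$. Let $L^\times$ be the complement of the zero section in $L$, and $M$ its pull-back to $\tilde Z$. We apply \S\ref{closure} to the tautological map $\psi:M\to H$ and to $\alpha=d\psi$. The leaves of $\psi$ have dimension $l$ and map by local isomorphisms to those of $\ker\theta_L$. The function $\|\psi\|$ descends to $Y$ and is $G$-invariant.

For a bounded operator $A$ on $H$, write $\eta=\sum\eta_j\,dz_j$ and put
$$\Omega_A=\Big(i\sum_{j,k}\langle A\eta_j,\eta_k\rangle\,dz_j\wedge d\bar z_k\Big)\wedge\kappa^{l-1}.$$
This is a closed form on $\tilde Z$, which we pull back to $M$. Let $dg$ be a right Haar measure on $G$. For a smooth form $\tau$ with compact support $K$ on $Y$, set
$$I(\tau,A)=\int_G p^*g^*\tau\wedge\Omega_{\pi(g)^{-1}A\pi(g)}\,dg .$$
By properness this is a smooth form on $M^\circ$, and $dI(\tau,A)=I(d\tau,A)$. We have $\gamma^*\Omega_A=\Omega_{\pi(\gamma)^{-1}A\pi(\gamma)}$ for $\gamma\in\pi_1(Z)$. So $I(\tau,A)$ is invariant, and descends to a Zariski open subset of $L^\times$.

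Its support is relatively compact in $L^\times$, since $\|\psi\|$ is $G$-invariant. It is also bounded. Indeed $\|dp(v)\|=\|d\psi(v)\|$, and for any $y\in Y$ the set $\{g:gy\in K\}$ lies in a right translate of the fixed compact set $\{g:gK\cap K\neq\emptyset\}$.

Stokes' formula holds for a bounded form with bounded differential on the complement of a proper analytic subset. For $\tau$ of top degree, the number
$$\Phi(\tau,A)=\int_{L^\times}I(\tau,A)$$
therefore vanishes when $\tau$ has a compactly supported primitive. As $Y$ is connected, we get
$$\Phi(\tau,A)=\Big(\int_Y\tau\Big)\,\Phi(A)$$
for some linear form $\Phi$.

If $\tau\geq0$ and $A\geq0$, the integrand is non-negative, because $p^*\tau$ saturates the directions transverse to the leaves. Let $P_v$ denote the orthogonal projection on the line through $v$. Monotone convergence gives $\sum_j\Phi(P_{e_j})=\Phi(1)<\infty$ for an orthonormal basis $(e_j)$. So there is a non-negative operator $D$ of trace $\Phi(1)$ with $\Phi(P_v)=\langle Dv,v\rangle$ for all unit vectors $v$.

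For $a\in G$, the change of variable $g\mapsto ag$ gives
$$I\big(a^*\tau,\pi(a)^{-1}A\pi(a)\big)=\delta(a)\,I(\tau,A),$$
where $\delta$ is a positive character of $G$. Thus $\Phi(\pi(a)^{-1}A\pi(a))=\delta(a)\Phi(A)$. If $\Phi(1)\neq0$, the choice $A=1$ shows that $\delta=1$. Then $D$ is a non-zero compact operator commuting with $\pi$, which is excluded.

Hence $\Phi(1)=0$, and $I(\tau,1)=0$ for all $\tau\geq0$. This says that $\Omega_1$, and so $\eta$, vanishes on the leaves.
\end{demo}

\subsection{The kernel of $\eta$ is a fibration}

\begin{prop}\label{fibration}
Let $\pi$ and $\eta$ be as in Theorem \ref{schwarz}. There exist a meromorphic fibration $\varphi:X\dashrightarrow B$ onto a compact K\"ahler manifold of dimension $r$, and dense Zariski open sets $U\subset X$ and $B^\circ\subset B$, such that $\varphi:U\to B^\circ$ is a proper holomorphic submersion and $\ker d\varphi=\ker\eta$ on $U$.
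\end{prop}

\begin{demo}
We work first on the modification $X_1$ carrying the Gauss bundle $N$.

\textbf{The Gauss map has rank $r$.} Apply Proposition \ref{flux} to the bundle $\PP(N)$ of lines in $N$ and to its tautological line bundle $L$. A tangent vector killed by the differential of the Gauss map lifts, at every point of the fibre of $\PP(N)$, to a vector of $\ker\theta_L$. At a general point it therefore lies in $\ker\eta$. So the Gauss map and $\eta$ define the same foliation.

We may thus apply \S\ref{closure} to $M=\wtx_1$, with $\psi$ the Gauss map and $\alpha=\eta$. We keep the notation $M^\circ$, $p$, $Y$, $G$, and set $X_1^\circ=M^\circ/\Gamma$.

\textbf{The group $G$ is discrete.} An element $\xi$ of its Lie algebra $\mathfrak g$ is a real holomorphic vector field on $Y$. Put
$$s_\xi=\eta(\xi)\circ p:M^\circ\To H.$$
This map is holomorphic. Let $v$ be in the domain of the generator of the one-parameter group $\pi(\exp t\xi)$, and let $v'$ be the derivative of $\pi(\exp(-t\xi))v$ at $t=0$. Cartan's formula gives
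$$d\langle s_\xi,v\rangle=\frac{d}{dt}\Big|_{t=0}\langle\pi(\exp t\xi)\eta,v\rangle=\langle\eta,v'\rangle.$$
The last form is closed and holomorphic on all of $\wtx_1$. So $\langle s_\xi,v\rangle$ extends holomorphically, and by Lemma \ref{extension} so does $s_\xi$.

We have $s_{\mathrm{Ad}(\gamma)\xi}(\gamma x)=\pi(\gamma)s_\xi(x)$. Hence $s$ is a holomorphic map to $\HH$ from the flat bundle defined by the adjoint action on $\mathfrak g\otimes\CC$. This action factors through $\pi(\Gamma)$, so $s=0$ by (V). Since $\eta$ is injective on $T_Y$, we obtain $\mathfrak g=0$.

\textbf{The general leaf has analytic closure of dimension $n-r$.} Now $G$ is the image of $\Gamma$, and it acts effectively and properly discontinuously. Take a top degree form $\tau\geq0$, not identically zero, supported in an open set of $Y$ disjoint from its other translates. The form $\sum_{g\in G}p^*g^*\tau$ descends to $X_1^\circ$. It is bounded, since $\|dp(v)\|=\|\eta(v)\|$.

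We integrate it against $\kappa^{n-r}$, with $\kappa$ a K\"ahler form. By Fubini's theorem, the closed submanifold $p^{-1}(Gy)/\Gamma$ of $X_1^\circ$ has finite volume for almost all $y$ with $\tau(y)>0$. By Bishop's theorem \cite{Bi64}, its closure in $X_1$ is analytic, of pure dimension $n-r$.

The compact subvarieties of dimension $n-r$ on which $\eta$ vanishes thus cover a set of positive measure. The cycle space of $X_1$ has countably many components, all compact \cite{Fu78}. So a compact irreducible family of such subvarieties covers $X_1$. Only one leaf passes through a general point, so they are the general fibres of a meromorphic fibration $\varphi$. Its base is in Fujiki's class, and we choose a K\"ahler model $B$.

\textbf{The fibration is almost holomorphic on $X$.} Let $\mu:X_2\to X$ be a smooth modification on which $\varphi$ becomes a morphism $\varphi_2$. Near a smooth fibre, $\eta$ is locally pulled back from $B$, so its rank is constant along that fibre. There is thus a dense Zariski open set $B^\circ$ over which $\varphi_2$ is smooth and $\ker d\varphi_2=\ker\eta$.

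The fibres of $\mu$ are connected, and $\eta$ vanishes on them. Any such fibre which meets $\varphi_2^{-1}(B^\circ)$ is therefore contracted by $\varphi_2$. So $\varphi$ is holomorphic and proper on $U=\mu(\varphi_2^{-1}(B^\circ))$, whose complement is analytic. It remains to shrink $B^\circ$.
\end{demo}

\section{Positivity on the base}

\subsection{Descent of semipositive forms}

In this section $\eta$ is pure, and $\varphi:U\to B^\circ$ is given by Proposition \ref{fibration}. We choose the modification $X_1\to X$ to be an isomorphism over $U$, and such that $\varphi$ is holomorphic on $X_1$. Over $U$, the form $\eta$ identifies $N$ with $\varphi^*T_B$.

We get a meromorphic map $\PP(N)\dashrightarrow\PP(T_B)$, which is a proper submersion with connected fibres over $B^\circ$. By Hironaka's flattening theorem \cite{Hi75}, it has a holomorphic model
$$h:P\To S$$
with all fibres of dimension $n-r$. Here $P$ is a normal modification of $\PP(N)$, and $S$ is a compact K\"ahler manifold which is a modification of $\PP(T_B)$. Nothing is changed over $B^\circ$, and we denote by $P^\circ$ and $S^\circ$ the parts lying over $B^\circ$.

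Two smooth closed semipositive forms on $\PP(N)$ are of interest. The first is $\theta=\theta_L$, for the tautological bundle $L$. The second is $\omega=i\sum\langle\eta_j,\eta_k\rangle dz_j\wedge d\bar z_k$. Both vanish on the fibres of $h$ in $P^\circ$, so they are pulled back there from forms $\theta_0$ and $\omega_0$ on $S^\circ$.

\begin{lem}\label{descent}
The forms $\theta_0$ and $\omega_0$ extend to closed positive currents on $S$ with continuous local potentials. They satisfy $h^*\theta_0=\theta$ and $h^*\omega_0=\omega$ on $P$.
\end{lem}
\begin{demo}
The argument is the same for both. Let $\kappa$ be a K\"ahler form on $X_1$. On $S^\circ$, the form $\theta_0$ is a constant multiple of $h_*(\theta\wedge\kappa^{n-r})$. This closed positive current gives the extension, and it has no mass on proper analytic subsets.

Let $w$ be a local potential of $\theta_0$. A prime divisor of $P\setminus P^\circ$ maps onto a divisor of $S$, by equidimensionality. The generic Lelong number of $w\circ h$ along it is thus zero. By the support theorem, $\ddb(w\circ h)=\theta$ on the smooth locus of $P$.

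So $w\circ h$ differs locally from a smooth potential of $\theta$ by a function which is pluriharmonic on the smooth locus. As $P$ is normal, this function and its opposite have plurisubharmonic extensions, which are opposite and hence continuous. Therefore $w\circ h$ is continuous, and so is $w$.
\end{demo}

In particular the class $[\theta_0]$ is nef.

\subsection{The null locus does not dominate the base}

\begin{lem}\label{positive}
If $Z_0\subset S$ is an irreducible subvariety of dimension $d$ which dominates $B$, then $\int_{Z_0}[\theta_0]^d>0$.
\end{lem}
\begin{demo}
The closure of $h^{-1}(Z_0\cap S^\circ)$ in $\PP(N)$ is irreducible and dominates $X$. Let $Z$ be a K\"ahler resolution of it. The image of $\pi_1(Z)$ has finite index in $\Gamma$.

Let $H'$ be the closed span of the fibres of $L$ over $\tilde Z$, and $\eta'$ the projection of $\eta$ on $H'$. The representation of $\pi_1(Z)$ on $H'$ is weakly mixing. By Proposition \ref{flux}, $\eta'$ vanishes on $\ker(\theta|_Z)$ at the general point of $Z$. By purity, $\ker\eta'=\ker\eta=\ker d\varphi$ at the general point of $X$.

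It follows that a null vector of $\theta_0|_{Z_0}$ at a general point is tangent to a fibre of $\PP(T_B)\to B$. On these fibres $\theta_0$ is a Fubini--Study form, so the vector is zero. Thus $\theta_0|_{Z_0}$ is generically positive definite. Since the potentials are continuous, Bedford--Taylor theory gives
$$\int_{Z_0}[\theta_0]^d\geq\int_{Z_0\cap S^\circ}\theta_0^d>0.$$
\end{demo}

We combine this with the K\"ahler form of Nakamaye's theorem, due to Collins and Tosatti.

\begin{thm}[Th. 1.1, \cite{CT15}, with Th. 3.17, \cite{Bo04}]\label{nakamaye}
Let $\beta$ be a smooth closed $(1,1)$-form on a compact K\"ahler manifold $S$, whose class is nef and satisfies $\int_S\beta^{\dim S}>0$. There exist a quasi-plurisubharmonic function $\chi_0$ and a K\"ahler form $\kappa_S$ with $\beta+\ddb\chi_0\geq\kappa_S$. Moreover $\chi_0$ is smooth outside a proper analytic subset, each irreducible component $Z_0$ of which satisfies $\int_{Z_0}\beta^{\dim Z_0}=0$.
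\end{thm}

\subsection{The Schwarz lemma}\

\medskip
\begin{demo}[ of Theorem \ref{schwarz}]
Assume first that $\eta$ is pure. Write
$$\theta_0=\beta+\ddb w,\qquad\omega_0=\beta'+\ddb w',$$
with $\beta,\beta'$ smooth and $w,w'$ continuous. By Lemma \ref{positive}, Theorem \ref{nakamaye} applies to $\beta$, and the singular locus of $\chi_0$ does not dominate $B$. We shrink $B^\circ$, and $U$ accordingly, so that $\chi_0$ is smooth on $S^\circ$.

Choose $\delta>0$ with $\delta\beta'\leq\kappa_S$, and put $\chi=\chi_0-w+\delta w'$. This function is bounded above, and we subtract a constant so that $\chi\leq0$. It is continuous on $S^\circ$, and
\begin{equation}\label{curv}
\theta_0+\ddb\chi\geq\delta\,\omega_0 .
\end{equation}
For $v\in T_U$ with $d\varphi(v)\neq0$, the quantity $\|\eta(v)\|^2e^{\chi([d\varphi(v)])}$ depends only on $d\varphi(v)$. It is the square of a continuous positive definite Finsler metric $F_0$ on $B^\circ$.

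Let $f$ be a holomorphic map from the unit disc to $X$, with $f(0)\in U$ and $d\varphi(f'(0))\neq0$. It lifts to $X_1$. The section $\eta(f')$ of $N$ is not identically zero, so it defines a lift of $f$ to $\PP(N)$, and then a lift $\hat f$ to $P$. Put
$$u=\log\|\eta(f')\|^2+\chi\circ h\circ\hat f.$$
We have $\ddb\log\|\eta(f')\|^2\geq\hat f^*\theta$. By Lemma \ref{descent} and \eqref{curv}, the function $u$ is subharmonic, and
$$\ddb u\geq\delta\,\hat f^*\omega=\delta\,\|\eta(f')\|^2\,i\,dz\wedge d\bar z\geq\delta\,e^u\,i\,dz\wedge d\bar z.$$
The Ahlfors--Schwarz lemma for singular metrics \cite[Lemma 3.2]{De97} gives $e^{u(0)}\leq2/\delta$. In other words, $k_X\geq F\circ d\varphi$ on $U$, with $F=\sqrt{\delta/2}\,F_0$.

In general, take the finite \'etale cover and the pure forms $\eta_j$ of Lemma \ref{pure}. Each of them spans a weakly mixing subrepresentation satisfying (V). We thus get proper maps $\varphi_j:U_j\to B_j^\circ$ and metrics $F_j$. The map
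$$\varphi=(\varphi_1,\dots,\varphi_m):\bigcap_jU_j\To\prod_jB_j^\circ$$
is proper, and its differential has the same kernel as $\eta$ at the general point. The metric $F=\max_jF_j$ has the required property.
\end{demo}

\appendix

\section{Flat bundles when $d_{\wtx}$ vanishes}

We prove here the second part of Lemma \ref{condV}. We need three known results, the first two on a polarised projective manifold.

\begin{enumerate}[(i)]
\item A flat bundle has a Griffiths transverse filtration whose graded Higgs sheaf is torsion free and slope semistable (\cite{Si10} for curves, \cite[Th. 5.5]{La14} in general).
\item A slope semistable torsion free Higgs sheaf with vanishing Chern classes is locally free, and is an extension of stable Higgs bundles with vanishing Chern classes. A polystable one which is fixed by the $\CC^*$-action underlies a polarised complex variation of Hodge structures \cite[Th. 2 and \S4]{Si92}.
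\item Period maps are Lipschitz for the Kobayashi pseudodistance of the universal cover \cite{GS69}. They extend across an analytic subset when the local system does \cite{Gr70}.
\end{enumerate}

Assume that $d_{\wtx}\equiv0$, and let $s:V\to\HH$ be a non-zero holomorphic map from a flat bundle on a finite cover, which we still call $X$. We pass to Jordan--H\"older factors and to further finite covers. We may then assume that $V$ is irreducible, that its algebraic monodromy group is connected, and that the monodromy of $\mathrm{End}(V)$ is torsion free.

By Theorem \ref{zuo}, on some K\"ahler modification $X_1$ of $X$, the bundle $\mathrm{End}(V)$ is the pull-back of a flat bundle $W$ on a projective manifold. Let $\mathrm{gr}\,W$ be the Higgs sheaf given by (i). By (ii) it is locally free, so the filtration is by subbundles. It is fixed by the $\CC^*$-action, and so is the direct sum of its stable factors. This sum thus underlies a variation of Hodge structures.

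We pull this variation back to $X_1$, and descend it to $X$ by (iii). Its period map is constant, because $d_{\wtx}\equiv0$. So its Higgs field vanishes, and the stable factors of $\mathrm{gr}\,W$ are unitary flat bundles.

The bundle $\mathrm{End}(V)$ on $X_1$ is therefore an iterated extension of unitary flat bundles, up to passing to the graded bundle of a filtration. A subsheaf has the same degree as its graded sheaf, so $\mathrm{End}(V)$ is semistable of degree $0$. A subsheaf $V'\subset V$ of positive degree would give a subsheaf $V'\otimes V^*\subset\mathrm{End}(V)$ of positive degree. Hence $V$ is semistable on $X_1$, and Lemma \ref{semistable} gives $s=0$, a contradiction.\hfill$\square$

\end{document}
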